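\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\supp}{{\rm supp}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ddbar}{{\partial\overline\partial}}
\renewcommand{\Re}{{\rm Re}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Tc}{\mathscr{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}

\title{Exponential mixing and speed of equidistribution for singular holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

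\begin{document}
\maketitle

\begin{abstract}
Consider a holomorphic foliation on a compact K\"ahler surface, with hyperbolic singularities and without directed positive closed currents, e.g.\ a generic foliation of degree at least two in the projective plane. We prove that the heat diffusion along the leaves, started at any regular point, converges exponentially fast to the harmonic measure. We then solve the $\ddbar$-equation along the leaves with bounded solutions and obtain the optimal speed of convergence for the Nevanlinna currents of every leaf. This settles a problem of Dinh and Sibony for these foliations. The main tool is a square integrable transverse metric which the diffusion contracts.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 37A25, 32U40.

\bigskip
\noindent
{\bf Notation.} The unit disc $\D$ and the leaves carry the Poincar\'e metric of curvature $-1$. Its area form is $\omega_P$, its covariant derivative is $\nabla$ and its Laplacian is $\Delta$, so $(\Delta f)\omega_P=2i\ddbar f$. We put $[f]_2:=|\nabla f|+|\nabla^2f|$. The open hyperbolic disc of center $\xi\in\D$ and of radius $r$ is $B(\xi,r)$. The leaf through $x$ is $L_x$, and $\phi_x:\D\to L_x$ is a universal covering with $\phi_x(0)=x$. The signs $\lesssim$, $\gtrsim$, $\simeq$ stand for inequalities up to positive multiplicative constants.

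\section{Introduction}

Let $\Fc$ be a holomorphic foliation on a compact K\"ahler surface $(X,\omega)$ with singular set $E$. In general $\Fc$ has no invariant transverse measure. Following Garnett \cite{Garnett}, one then studies its statistics through the heat diffusion $S_t$ on the leaves. One can also use the Nevanlinna currents
$$\tau^x_r:=\frac{1}{\Tc_x(r)}(\phi_x)_*\Big(\log^+\frac r{|\xi|}\Big),\qquad
\Tc_x(r):=\int_\D\log^+\frac r{|\xi|}\,\phi_x^*\omega .$$
Dinh--Nguy\^en--Sibony \cite{DNS12} developed the diffusion in the presence of singularities and proved ergodic theorems for both kinds of averages.

Assume that the singularities are hyperbolic and that $\Fc$ directs no non-zero positive closed current. By Jouanolou \cite{Jouanolou}, Lins Neto--Soares \cite{LNS} and Brunella \cite{Brunella}, almost every foliation of degree $d\geq2$ in $\P^2$ is of this type. Then $\Fc$ directs a unique positive $\ddbar$-closed current $T$ of mass 1, and $\tau_r^x\to T$ for every $x\notin E$. This is due to Forn\ae ss--Sibony \cite{FS} in $\P^2$ and to Dinh--Nguy\^en--Sibony \cite{DNS22} in general. For transversely conformal foliations without singularities, the convergence of the diffusion was studied by Deroin--Kleptsyn \cite{DK}.

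The theorems of \cite{DNS12,DNS22,FS} give no rate. Dinh and Sibony asked for an estimate of the speed of convergence of $\tau^x_r$ \cite[Problem 2.2]{DS}. The best result that we know is due to Chen \cite{Chen}. He constructs a foliation without singularities, whose holonomy consists of Diophantine translations of a torus, for which the speed is $1/|\log(1-r)|$. The limit current is closed in his example. He lists as open the cases of a foliation given in advance, of projective space, and of non-closed currents \cite[Section 5]{Chen}.

We solve the problem for all the foliations covered by the above unique ergodicity theorem. Let $m$ be the probability measure proportional to $T\wedge\omega_P$, and let $\rho(x)\simeq 1+|\log\dist(x,E)|$. Our main result, Theorem \ref{th_mixing}, gives a constant $\kappa>0$ such that
$$|S_tf(x)-\langle m,f\rangle|\lesssim\rho(x)^{1/4}e^{-\kappa\alpha t}\|f\|_{\Cc^\alpha}$$
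for {\it every} $x\notin E$ and every H\"older function $f$ on $X$. We deduce in Theorem \ref{th_speed} that
$$|\langle\tau_r^x-T,\theta\rangle|\lesssim\frac{\|\theta\|_{\Cc^\alpha}}{\Tc_x(r)}
\qquad\mbox{and}\qquad
\Tc_x(r)=c\log\frac1{1-r^2}+O\big(\rho(x)^{1/4}\big)$$
for H\"older $(1,1)$-forms $\theta$, with constants independent of $x$ and with $c>0$. This speed cannot be improved at any point. A central limit theorem also follows.

For products of random matrices, such estimates come from Le Page's contraction of H\"older norms \cite{LePage}, which relies on exponential moments. Here the derivative of the holonomy along a path of length 1 can be as large as $e^{c\rho}$. Even the integrability of its logarithm is a difficult theorem, due to Nguy\^en \cite{Nguyen}. Moreover, the known transverse modulus of continuity of the Poincar\'e metric is only logarithmic \cite{DNS14}.

The idea that we take from \cite{DNS12} is to solve leafwise equations in a Hilbert space attached to the whole foliated space, by the Lax--Milgram theorem. This requires no transverse regularity, and the singularities enter through the finiteness of a Poincar\'e mass. We apply it to {\it square roots of directed currents}, that is, to metrics on the normal bundle. The Laplacian is symmetric on these objects, and the absence of closed currents gives it a spectral gap. We obtain a transverse metric $G$ with $\Delta G\leq-cG$. It is only locally square integrable and is defined on Lebesgue-almost every leaf. The second step is to average $G$ over a small transverse disc carried by the holonomy. The average is a barrier on an {\it arbitrary} leaf. Since the transversals have real dimension 2, square integrability is exactly what makes this barrier uniformly small for small discs.

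The use of half-densities goes back to Furstenberg \cite{Furstenberg}. A related conformal invariance underlies the spectral gap of Dinh--Kaufmann--Wu for random M\"obius maps \cite{DKW}. We also use Sullivan's duality \cite{Sullivan} and weights in the manner of Agmon \cite{Agmon}. Nearby leaves are compared by projection, as in \cite{DK,DNS14}. The last step is a variant of the Doeblin--Fortet and Harris arguments, see e.g.\ Hairer--Mattingly \cite{HM}.

\section{Foliations with hyperbolic singularities} \label{section_foliation}

This section fixes the setting and describes the geometry of the leaves. Let $(X,\omega)$ be a compact K\"ahler surface and $\Fc$ a holomorphic foliation with finite, possibly empty, singular set $E$. Put $X^*:=X\setminus E$. A positive $(1,1)$-current is {\it directed} if its product with the local holomorphic 1-forms defining $\Fc$ vanishes. A singularity is {\it hyperbolic} if the eigenvalues $\lambda_1,\lambda_2$ of a defining vector field are non-zero and $\lambda_1/\lambda_2\notin\R$. We always assume the following.

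\medskip\noindent
{\bf (H)} {\it The singularities are hyperbolic and $\Fc$ directs no non-zero positive closed current.}

\begin{theorem}[\cite{FS}, {\cite[Th. 1.1]{DNS22}}] \label{th_unique}
Under {\rm (H)}, there is a unique directed positive $\ddbar$-closed current $T$ on $X$ with $\langle T,\omega\rangle=1$.
\end{theorem}

By Poincar\'e's linearization theorem, each singular point has coordinates $(x_1,x_2)$, defined on a neighbourhood of the closed unit bidisc, in which $\Fc$ is given by
$$Z=\lambda_1x_1\frac\partial{\partial x_1}+\lambda_2x_2\frac\partial{\partial x_2}\cdot$$
The words ``near $E$'' refer to a small punctured neighbourhood of the origin in these charts. There, we parametrize the leaves by the time $\zeta$ of the flow $(x_1e^{\lambda_1\zeta},x_2e^{\lambda_2\zeta})$. The functions $s_j:=-\log|x_j|$ are real affine in $\zeta$. Call {\it angular} a smooth function of $s_2/s_1$ which is constant for $s_2/s_1\leq1/2$ and for $s_2/s_1\geq2$.

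Choose a smooth convex function $\mu$ with $\mu(t)=|t|$ for $|t|\geq1/3$. Fix a smooth function $\rho\geq1$ on $X^*$ and a smooth Hermitian metric $\beta$ on the tangent bundle of the leaves such that, near $E$,
$$\rho=\frac{s_1+s_2}2\Big[1-\mu\Big(\frac{s_1-s_2}{s_1+s_2}\Big)\Big],\qquad
\beta=\rho^{-2}id\zeta\wedge d\overline\zeta.$$
We have $\rho=\min(s_1,s_2)$ unless $1/2<s_2/s_1<2$. So $\rho$ is smooth across the axes and $\rho\simeq-\log\|x\|$. As a function of $(s_1,s_2)$, it is positive, concave and homogeneous of degree 1. Its two partial derivatives are therefore non-negative angular functions without common zero. Since $\lambda_1/\lambda_2\notin\R$, we get $|\partial\rho/\partial\zeta|\simeq1$. By concavity, $\rho$ is superharmonic on the leaves near $E$.

The derivatives of order $j$ in $\zeta$ are $O(\rho^{-j})$ for an angular function and $O(\rho^{1-j})$ for $\rho$. Hence, in the coordinate $\zeta/\rho(x)$ and on a disc of fixed radius, the coefficient of $\beta$ is bounded below, and is bounded with all its derivatives. The curvature $K_\beta$ of $\beta$ is angular near $E$. Let $\Delta_\beta$ be the Laplacian of $\beta$.

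The comparison below is known, see \cite{DNS14}. We recall its short proof.

\begin{lemma} \label{lemma_poincare}
The leaves are hyperbolic and $\omega\lesssim\omega_P=e^\varphi\beta$ on them, where $\varphi$ and $[\varphi]_2$ are bounded on $X^*$.
\end{lemma}
\proof
Holomorphic maps from $\D$ to the leaves have uniformly bounded derivative at 0 with respect to $\omega$. Otherwise, Brody's lemma gives a non-constant entire curve tangent to $\Fc$, and its Ahlfors currents contradict (H). So the leaves are hyperbolic and $\omega\lesssim\omega_P$. Schwarz's lemma, applied to plaques and to the flow discs $|\zeta|<c\rho(x)$ with $c$ small, gives $\omega_P\lesssim\beta$.

Let $x$ be near $E$ with, say, $|x_1|\geq|x_2|$. Then $\phi_x$ sends a disc of fixed radius into the unit bidisc. On this disc $x_1\circ\phi_x$ does not vanish, because the axes are invariant. Schwarz's lemma for the punctured disc gives $|(\log x_1\circ\phi_x)'(0)|\lesssim\rho(x)$, that is, $\beta\lesssim\omega_P$. Thus $\varphi$ is bounded. The bound on $[\varphi]_2$ follows from interior estimates for the curvature equation
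\begin{equation} \label{eq_curv}
\Delta_\beta\varphi=2e^\varphi+2K_\beta .
\end{equation}
\endproof

The function $\varphi$ is measurable and the maps $\phi_x$ can be chosen measurably \cite[Section 3]{DNS12}. The lemma shows that $\zeta/\rho(x)$ is a coordinate on a disc of fixed radius in the universal cover of $L_x$. It also gives
\begin{equation} \label{eq_rho}
[\log\rho]_2\lesssim1\ \mbox{ on }X^*,\qquad
\Delta\rho\leq0\ \mbox{ and }\ |\nabla\log\rho|\gtrsim1\ \mbox{ near }E.
\end{equation}

Let $p(\xi,\xi',t)$ be the heat kernel of $\D$. The diffusion is the semi-group
$$S_tu(x):=\int_\D p(0,\cdot,t)(u\circ\phi_x)\omega_P .$$
We use freely the interior estimates and the strong maximum principle for the heat equation on $\D$. We also use the maximum principle for bounded subsolutions on $[0,t]\times\D$. See \cite{Chavel} for background.

\begin{lemma} \label{lemma_lyap}
Let $0<b<1$. There are $c,C>0$ such that $S_t\rho^b\leq e^{-ct}\rho^b+C$ for all $t\geq0$. Moreover, the mean of $\rho^b\circ\phi_x$ on any circle of center $0$ is at most $\rho(x)^b+C$.
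\end{lemma}
\proof
By \eqref{eq_rho}, we have $\Delta\rho^b\leq-c\rho^b$ near $E$, hence $\Delta\rho^b\leq C-c\rho^b$ on $X^*$. The function $\rho^b\circ\phi_x$ and its first two derivatives grow at most exponentially. So $\partial_tS_t\rho^b=S_t\Delta\rho^b$, and the first assertion follows by integration, with a new constant $C$.

The mean $F(R)$ on the circle of hyperbolic radius $R$ satisfies
$$(F'\sinh R)'\leq(C-cF)\sinh R.$$
In particular $F'\leq C$. If $R\geq1$ and $F(R)$ exceeds a large constant, then $F$ is large on $[R-1,R]$, and integrating over this interval gives $F'(R)<0$. Hence $F-F(0)$ is bounded above by a constant.
\endproof

\begin{proposition} \label{prop_primitive}
There is a smooth real $1$-form $\eta$ on $X^*$ whose restriction to the leaves is uniformly bounded for the Poincar\'e metric and satisfies $d\eta\geq\omega_P$.
\end{proposition}
\proof
We begin as in \cite{Sullivan}. The directed positive currents of mass 1 on $X$ form a compact convex set. By (H), it does not meet the space of closed currents. The Hahn--Banach theorem gives a smooth real 2-form which is at least 1 on this set and vanishes on closed currents. Such a form is exact; write it as $d\eta_0$. Testing on currents supported at one point gives $d\eta_0\geq\omega$ on the leaves.

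By Lemma \ref{lemma_poincare} and \eqref{eq_rho}, $\eta_0$ and $d^c\log\rho$ are bounded on the leaves, and $-dd^c\log\rho\gtrsim\omega_P$ near $E$. We take $\eta:=A^2\eta_0-Ad^c\log\rho$ with $A$ large.
\endproof

\section{Laplace equation for transverse metrics} \label{section_metric}

We now carry over the Hilbert space method of \cite[Sections 5 and 6]{DNS12} to the normal bundle $\Nc:=TX/T\Fc$ over $X^*$.

A {\it density} is a real measurable function $H$ on $\Nc$ such that $H(c\nu)=|c|H(\nu)$ for $c\in\C$. In a flow box with coordinates $(z,w)$ and plaques $\{w={\rm const}\}$, it is written $H=h(z,w)|dw|$. A change of flow box multiplies $h$ by a positive factor which is constant on the plaques. So $\nabla$ and $\Delta$ act on densities through $h$.

A section $\nu$ of $\Nc$ along a leaf is {\it flat} if $dw(\nu)$ is locally constant. The universal cover of a leaf carries a non-zero flat section $\nu$, unique up to a constant, and $H(\nu)$ is then a function on $\D$. An inequality such as $\Delta H\leq-cH$ is the same as the corresponding inequality for these functions.

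The product $HH':=hh'\,idw\wedge d\overline w$ of two densities is a globally defined form. Put
$$\langle H,H'\rangle:=\int_{X^*}HH'\wedge\omega_P,\qquad\|H\|^2:=\langle H,H\rangle,$$
and use the same notation for gradients. Thus $\|H\|^2$ is the Poincar\'e mass of the directed positive current $H^2$. Let $\Hc^1$ be the completion of the space of smooth densities with compact support in $X^*$ for the norm $(\|H\|^2+\|\nabla H\|^2)^{1/2}$.

\begin{lemma} \label{lemma_gap}
There is $c_0>0$ such that $\|\nabla H\|^2\geq4c_0\|H\|^2$ for $H\in\Hc^1$.
\end{lemma}
\proof
For $H$ smooth with compact support, Proposition \ref{prop_primitive} and Stokes' formula give
$$\|H\|^2\leq\int H^2\wedge d\eta=-\int d(H^2)\wedge\eta\lesssim\|H\|\,\|\nabla H\|.$$
Only leafwise components occur, because of the factor $dw\wedge d\overline w$.
\endproof

We next choose a reference density. Near $E$, put
$$r_1:=|x_1|+|x_2|^2,\qquad r_2:=|x_2|+|x_1|^2,$$
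and fix a Hermitian metric $g$ on $X^*$ which is equal there to
$$\frac{|dx_1|^2}{|x_1|^2+|x_2|^4}+\frac{|dx_2|^2}{|x_2|^2+|x_1|^4}\cdot$$
The {\it normalized chart} at $x$ has coordinates $(y_j-x_j)/r_j(x)$, $j=1,2$. On a ball of fixed small radius in this chart, we have $r_j(y)\simeq r_j(x)$. So $g$ is comparable there with the Euclidean metric, and $Z$ has norm $\simeq1$. Away from $E$, the normalized charts are translates of finitely many fixed charts.

When $s_1\leq2s_2$, we have $r_1\leq2|x_1|$. In this case $\log(y_1/x_1)$ is bounded and holomorphic in the normalized chart, and the vertical line $\{y_1=x_1\}$ is uniformly transverse to $\Fc$. The symmetric statement holds when $s_2\leq2s_1$. It follows that $\rho$ and $K_\beta$ are Lipschitz for $g$. Let $G_0$ be the quotient norm induced by $g$ on $\Nc$.

\begin{lemma} \label{lemma_G0}
We have $\|\rho^{-a}G_0\|<\infty$ for every $a>0$. If $\nu$ is a flat section on the universal cover of a leaf, then, with a uniform constant,
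$$\int_{B(\xi,1)}G_0(\nu)\,\omega_P\gtrsim G_0(\nu(\xi))\quad\mbox{for}\quad\xi\in\D.$$
\end{lemma}
\proof
Both assertions need a proof only near $E$. The form $G_0^2\wedge\omega_P$ is comparable with $\rho^{-2}$ times the volume form of $g$. Since
$$\int_{|x_2|\leq|x_1|}\frac{idx_2\wedge d\overline x_2}{|x_2|^2+|x_1|^4}\lesssim\log\frac1{|x_1|},$$
the shell $n\leq-\log\|x\|\leq n+1$ has $g$-volume $O(n)$. The first assertion follows from the convergence of $\sum n^{-1-2a}$.

Let $x$ be the image of $\xi$ and assume $s_1\leq s_2$ at $x$. For a small constant $c$, we have $s_1\leq2s_2$ on the flow disc $|\zeta|<c\rho(x)$, which we regard as a subset of $B(\xi,1)$. There we can take $\nu=e^{\lambda_2\zeta}\partial/\partial x_2$, and
$$G_0(\nu)\simeq\frac{|e^{\lambda_2\zeta}|}{r_2}=\frac1{|x_2|+|x_1|^2|e^{(2\lambda_1-\lambda_2)\zeta}|}\cdot$$
On the half-disc $\Re((2\lambda_1-\lambda_2)\zeta)\leq0$, the last expression is at least its value at 0. This half-disc has Poincar\'e area $\gtrsim1$.
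\endproof

The next proposition provides the contracted metric.

\begin{proposition} \label{prop_G}
For every small $a>0$ there is a positive density $G$ with the following properties. It is defined on a union of leaves of full Lebesgue measure, is smooth along these leaves, and is locally square integrable on $X^*$. On these leaves,
$$\Delta G\leq-c_0G,\qquad[G]_2\leq C_0G,\qquad G\gtrsim\rho^aG_0,$$
where $C_0$ is an absolute constant.
\end{proposition}
\proof
By \eqref{eq_rho}, the bilinear form
$$e(H,H'):=\big\langle\nabla(\rho^{2a}H),\nabla(\rho^{-2a}H')\big\rangle-c_0\langle H,H'\rangle$$
is continuous on $\Hc^1$. By Lemma \ref{lemma_gap}, it is coercive for $a$ small, since
$$e(H,H)=\|\nabla H\|^2-4a^2\|H\nabla\log\rho\|^2-c_0\|H\|^2\geq\tfrac12\|\nabla H\|^2.$$
Lemma \ref{lemma_G0} and the Lax--Milgram theorem give $H_1\in\Hc^1$ with $e(H_1,H')=\langle\rho^{-a}G_0,H'\rangle$ for all $H'\in\Hc^1$. The negative part $H_1^-$ belongs to $\Hc^1$, and $-e(H_1^-,H_1^-)=e(H_1,H_1^-)\geq0$. Thus $H_1\geq0$. The density $H:=\rho^{2a}H_1$ is locally square integrable and is a weak solution of
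\begin{equation} \label{eq_H}
-\Delta H=c_0H+\rho^aG_0 .
\end{equation}

In a flow box, test this equation on products of a function of $w$ with functions of $z$ from a countable dense family. We find that it holds in the sense of distributions on almost every plaque. The saturation of a null set of plaques is null, because it is obtained by countably many holonomy maps. So \eqref{eq_H} holds on almost every leaf. On the universal cover of such a leaf, $h:=H(\nu)$ coincides almost everywhere with a non-negative superharmonic function.

Fix a smooth radial probability density $k$ on $(\D,\omega_P)$, supported in $B(0,1/2)$ and positive on $\overline{B(0,1/4)}$. Hyperbolic convolution with $k$ commutes with the isometries of $\D$ and with $\Delta$. So $G(\nu):=k*h$ defines a density which is smooth on these leaves, and $\Delta G\leq-c_0G$.

The mean $\overline h(r)$ of $h$ on the circle of center $\xi$ and of radius $r$ is non-increasing in $r$. This gives $G\leq H$ almost everywhere, so $G$ is locally square integrable. It also gives
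$$[k*h]_2(\xi)\lesssim\int_{B(\xi,1)}h\,\omega_P\lesssim\int_{B(\xi,1/4)}h\,\omega_P\lesssim(k*h)(\xi)$$
with absolute constants. Finally, by Green's formula and \eqref{eq_H},
$$(k*h)(\xi)\geq\overline h(1)-\overline h(2)\gtrsim\int_{B(\xi,1)}\rho^aG_0(\nu)\,\omega_P .$$
We conclude with Lemma \ref{lemma_G0}, since $\rho$ varies by a bounded factor on $B(\xi,1)$.
\endproof

\section{Comparison of nearby leaves} \label{section_leaves}

The aim of this section is to obtain from $G$ a barrier on every leaf. We first construct transversals which vary slowly with respect to the Poincar\'e metric.

Cover $X^*$ by finitely many open sets, each equipped with a holomorphic function $z_j$ which is a local coordinate on the leaves. At a singular point we use the two sets $\{x_j\neq0\}$ and the functions $z_j=\lambda_j^{-1}\log x_j$, defined up to additive constants. The other sets are flow boxes, relatively compact in $X^*$. Take a subordinate partition of unity $(\chi_j)$ such that, near $E$, $\chi_1$ is angular, vanishes for $s_1\geq2s_2$ and equals 1 for $s_2\geq2s_1$. Let $Z_j$ be the tangent field to $\Fc$ with $dz_j(Z_j)=1$. For $y$ close to $x$, define
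$$\Theta(x,y):=\sum_j\chi_j(x)\big(z_j(y)-z_j(x)\big)Z_j(x)\in T_x\Fc .$$

In the normalized chart at $x$, the map $\Theta(x,\cdot)$ is holomorphic and uniformly bounded. Its differential at $x$ is the identity on $T_x\Fc$. By the implicit function theorem, its zero set near $x$ is a disc $\Sigma_x$ of uniform size, uniformly transverse to $\Fc$. We parametrize it by a holomorphic map
$$\iota_x:\{\nu\in\Nc_x,\ G_0(\nu)<\epsilon_0\}\to\Sigma_x,\qquad\iota_x(0)=x,$$
which is uniformly bi-Lipschitz for $g$ and whose differential at 0 induces the identity of $\Nc_x$. Here $\epsilon_0>0$ is small and independent of $x$.

Let $\phi$ be a map into a leaf. A {\it shadow} of $\phi$ is a continuous map $\Psi$ into a leaf such that $\Psi(\xi)\in\Sigma_{\phi(\xi)}$ for all $\xi$. By transversality, a shadow exists locally and is locally determined by one of its values. On $\D$, we still write $\rho$ and $\beta$ for their pull-backs by the covering map under consideration.

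\begin{lemma} \label{lemma_shadow}
Let $\Psi$ be a shadow of $\phi_x$ on an open subset of $\D$, and put $d:=\dist_g(\phi_x,\Psi)$. Then $\Psi$ is smooth. For any $\Cc^2$ function $f$ on an open subset of the target leaf,
$$[f\circ\Psi]_2\lesssim[f]_2\circ\Psi,\qquad
\big|\Delta_\beta(f\circ\Psi)-(\Delta_\beta f)\circ\Psi\big|\lesssim d\cdot[f]_2\circ\Psi .$$
\end{lemma}
\proof
Away from $E$, the local shadows depend smoothly on the target plaque, and reduce to the identity when the two plaques coincide. The estimates follow by compactness.

Near $E$, let $\zeta$ and $\zeta'$ be the flow times measured from $\phi_x(\xi)$ and from $\Psi(\xi)$. For each $j$ such that $\phi_x(\xi)\in\supp(\chi_j)$, the difference of the values of $z_j$ is $\zeta'-\zeta+b_j$, with a constant $b_j=O(d(\xi))$. The equation $\Theta=0$ becomes
$$\zeta'=\zeta-\sum b_j\chi_j(\zeta).$$
The derivatives of order $l$ of $\chi_j$ are $O(\rho^{-l})$. After dividing both coordinates by $\rho(\phi_x(\xi))$, this map is therefore $O(d)$-close to the identity up to order 2. In these coordinates, the coefficients of $\beta$ at the two points differ by $O(d)$, because $\rho$ is Lipschitz for $g$. Both estimates follow.
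\endproof

\begin{lemma} \label{lemma_holonomy}
There are $c,C>0$ with the following property. Consider a path of Poincar\'e length at most $1$ from $x$ to $x'$ in a leaf, and a non-zero flat section $\nu$ along it. Let $\ell^*$ be the maximum of $G_0(\nu)$ on the path. Then, for $\sigma\in\C$ with $|\sigma|<c/\ell^*$, the path has a shadow starting at $\iota_x(\sigma\nu)$. It ends at $\iota_{x'}(h(\sigma)\nu)$, where $h$ is holomorphic and
$$|h(\sigma)-\sigma|\leq C\ell^*|\sigma|^2 .$$
\end{lemma}
\proof
We show that the shadow exists and that, at each time, its $g$-distance to the path is $O(|\sigma|G_0(\nu))$. This gives $|h(\sigma)|\lesssim|\sigma|$ for $|\sigma|<c/\ell^*$. Since $\nu$ is flat, we have $h'(0)=1$, and Schwarz's lemma applied to $h(\sigma)/\sigma-1$ yields the result.

We may cut the path into a bounded number of short pieces and treat each of them. Away from $E$, the claim follows by compactness. Near $E$, we can assume by symmetry that $s_1\leq2s_2$ along the piece. At each of its points, the disc $\Sigma$ and the vertical line are both uniformly transverse to $\Fc$ in the normalized chart. The holonomy between them is thus uniformly bi-Lipschitz on a disc of fixed size. So it suffices to prove the claim for the vertical lines. Their holonomy is the linear map $y_2\mapsto e^{\lambda_2\zeta}y_2$. Hence the normalized distance $|y_2-x_2|/r_2$ stays comparable with $|\sigma|G_0(\nu)$ along the piece. This quantity is small if $c$ is small.
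\endproof

In the following statement, the constants $\gamma>0$ and $C_1$ are independent of $a$. They and the implicit constant are also independent of $Y$, $\delta$, $x$ and $y$.

\begin{proposition} \label{prop_barrier}
Let $Y\subset X^*$ be compact and let $\delta>0$. Let $x\in Y$ and $y\in\Sigma_x\setminus\{x\}$, with $\dist_g(x,y)$ small enough in terms of $a$, $Y$ and $\delta$. Then there are an open set $\Omega\subset\D$ containing $0$, a shadow $\Psi$ of $\phi_x$ on $\Omega$ with $\Psi(0)=y$, a positive $\Cc^2$ function $\Xi$ on $\Omega$, and a smooth function $\psi:\D\to[0,1]$ with $\supp(\psi)\subset\Omega$, such that
\begin{enumerate}
\item[\rm(i)] $\psi(0)\geq1/2$ and $\Xi(0)\leq\delta$;
\item[\rm(ii)] $\Delta\Xi\leq-2\gamma\Xi$ and $|\nabla\Xi|\leq C_1\Xi$ on $\Omega$;
\item[\rm(iii)] $d+[\psi]_2\lesssim\rho^{-a}\Xi$ on $\supp(\psi)$, where $d:=\dist_g(\phi_x,\Psi)$.
\end{enumerate}
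\end{proposition}
\proof
Let $\nu$ be the flat section over $\D$ with $\iota_x(\nu(0))=y$. Put $\ell:=G_0(\nu)$ and $\widehat\ell(\xi):=\sup_{B(\xi,2)}\ell$. A {\it chain} to $\xi$ is a non-empty finite sequence of consecutive paths in $\D$, each of length less than 1, leading from 0 to $\xi$. Its {\it cost} is the sum of the maxima of $\ell$ on these paths. Let $D(\xi)$ be the infimum of the costs of chains to $\xi$. Then $\ell\leq D$ and $D(0)=\ell(0)$. The function $D$ is upper semi-continuous, since the last path of a chain can be slightly extended. Adding two geodesic segments to a chain gives
\begin{equation} \label{eq_osc}
|D(\xi')-D(\xi)|\leq2\widehat\ell(\xi)\quad\mbox{for}\quad\xi'\in B(\xi,2).
\end{equation}
Fix a small constant $\epsilon>0$, independent of $a,Y,\delta$, and put $\Omega:=\{D<4\epsilon\}$. This open set is connected. Since $x\in Y$, the number $\widehat\ell(0)$ tends uniformly to 0 with $\dist_g(x,y)$. We can thus assume that $\widehat\ell(0)\leq\epsilon/6$.

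\medskip\noindent
{\it The family of shadows.} Let $\xi\in\Omega$ and apply Lemma \ref{lemma_holonomy} successively along a chain to $\xi$ of cost less than $4\epsilon$. Start with $|\sigma|<2$. As long as the parameter has modulus at most 3, its total displacement is at most $36C\epsilon$, which we may take less than $1/2$. So the composite map $h_\xi$ is defined for $|\sigma|<2$ and $|h_\xi(\sigma)-\sigma|\leq1/2$. By Cauchy's estimate, $|h_\xi'-1|\leq1/2$ for $|\sigma|\leq1$.

The germ of $h_\xi$ at 0 is a holonomy germ. It does not depend on the chain, because $\D$ is simply connected. By analytic continuation, neither does $h_\xi$. We obtain shadows
$$\Psi_\sigma(\xi):=\iota_{\phi_x(\xi)}\big(h_\xi(\sigma)\nu(\xi)\big)$$
of $\phi_x$ on $\Omega$, holomorphic in $\sigma$. Take $\Psi:=\Psi_1$. The class $\nu_\sigma$ of $\partial\Psi_\sigma/\partial\sigma$ in $\Nc$ is flat along $\Psi_\sigma$. Indeed, in a flow box, $w\circ\Psi_\sigma$ is locally independent of $\xi$. For $|\sigma|\leq1$ we have
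\begin{equation} \label{eq_size}
\dist_g(\phi_x,\Psi_\sigma)\lesssim\ell<4\epsilon,\qquad G_0(\nu_\sigma)\simeq\ell .
\end{equation}

\medskip\noindent
{\it The barrier.} For almost every $\sigma$, the density $G$ is defined on the leaf containing the image of $\Psi_\sigma$. The function $F_\sigma:=G(\nu_\sigma)$ is then locally of the form $f\circ\Psi_\sigma$, with $\Delta f\leq-c_0f$ and $[f]_2\leq C_0f$. Recall that $\Delta_\beta=e^\varphi\Delta$. Lemma \ref{lemma_shadow} and \eqref{eq_size} give $[F_\sigma]_2\leq C_1F_\sigma$ and
$$\Delta_\beta F_\sigma\leq\big(-c_0e^{-\|\varphi\|_\infty}+O(\epsilon)\big)F_\sigma .$$
For $\epsilon$ small, we get $\Delta F_\sigma\leq-2\gamma F_\sigma$ with a constant $\gamma>0$. Define
$$\Xi:=\int_{|\sigma|<1}F_\sigma\,id\sigma\wedge d\overline\sigma .$$

By the Cauchy--Schwarz inequality, $\Xi(0)^2$ is at most $2\pi$ times the integral of the form $G^2$ over the transverse disc $\{\Psi_\sigma(0),\ |\sigma|<1\}$. This disc lies in one of finitely many fixed flow boxes covering $Y$. On each plaque, the coefficient of $G$ varies by a bounded factor. Hence
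$$\Xi(0)^2\leq C_Y\int_QG^2\wedge\omega_P,$$
where $Q$ is the union of the plaques which meet the disc. The volume of $Q$ tends uniformly to 0 with $\dist_g(x,y)$, and $G^2\wedge\omega_P$ is a locally integrable form. So $\Xi(0)\leq\delta$ when $y$ is close enough to $x$. The bound $[F_\sigma]_2\leq C_1F_\sigma$ now shows that $\Xi$ is finite on the connected set $\Omega$, and allows us to differentiate twice under the integral. This proves (ii).

By \eqref{eq_size} and Proposition \ref{prop_G}, we have $\Xi\gtrsim\rho^a\ell$ on $\Omega$. We claim that
\begin{equation} \label{eq_lower}
\Xi\gtrsim\rho^a\min(\epsilon,\widehat\ell\,)\quad\mbox{on}\quad\{D<\epsilon\}.
\end{equation}
From a point $\xi$ of this set, follow a geodesic towards a point of $B(\xi,2)$ where $\ell\geq\widehat\ell(\xi)/2$, and stop earlier if $\ell$ reaches $\epsilon$. The segment lies in $\{D<3\epsilon\}\subset\Omega$. At its end, $\ell\geq\min(\epsilon,\widehat\ell(\xi)/2)$. Since $\log\Xi$ and $\log\rho$ have bounded gradients along the segment, \eqref{eq_lower} follows.

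\medskip\noindent
{\it The cut-off.} Put $\widehat D(\xi):=\sup_{B(\xi,1)}D$. With the kernel $k$ of Section \ref{section_metric}, define
$$\psi:=k*\max(1-\widehat D/\epsilon,0).$$
Its support is contained in $\{D<\epsilon\}$. By \eqref{eq_osc}, we have $|\widehat D-D(\xi)|\leq2\widehat\ell(\xi)$ on $B(\xi,1)$. This gives $\psi(0)\geq1/2$ and $[\psi]_2\lesssim\min(1,\widehat\ell/\epsilon)$. Property (iii) now follows from \eqref{eq_size} and \eqref{eq_lower}.
\endproof

The same barrier controls the variation of the Poincar\'e metric.

\begin{corollary} \label{cor_metric}
If $a$ is small enough, the function $\Phi:=\varphi\circ\Psi-\varphi\circ\phi_x$ satisfies $|\psi\Phi|\lesssim\rho^{-a}\Xi$ on $\Omega$. In particular, $\varphi$ is continuous on $X^*$.
\end{corollary}
\proof
By \eqref{eq_curv}, Lemma \ref{lemma_shadow} and the Lipschitz property of $K_\beta$,
$$\Delta\Phi=2(e^\Phi-1)+O(d)=q\Phi+O(d),\qquad q\geq q_0:=2e^{-2\|\varphi\|_\infty}.$$
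Since $\Phi$ and $\nabla\Phi$ are bounded, (iii) gives $|(\Delta-q)(\psi\Phi)|\lesssim\rho^{-a}\Xi$. By (ii) and \eqref{eq_rho}, we have $\Delta(\rho^{-a}\Xi)\leq Ca\rho^{-a}\Xi$ with $C$ independent of $a$. Choose $a$ such that $Ca\leq q_0/2$. For a large constant $A$, we obtain
$$(\Delta-q)(\pm\psi\Phi-A\rho^{-a}\Xi)\geq0 .$$
Let $F$ be the positive part of $\pm\psi\Phi-A\rho^{-a}\Xi$. It vanishes outside $\supp(\psi)$, so it extends by zero to a bounded continuous function on $\D$ with $\Delta F\geq q_0F$ in the weak sense. Then $e^{q_0t}F$ is a subsolution of the heat equation. Thus $e^{q_0t}F\leq\sup F$ for all $t$, and $F=0$.

At $\xi=0$ we get $|\varphi(y)-\varphi(x)|\lesssim\delta$. As $\nabla\varphi$ is bounded, $\varphi$ is continuous.
\endproof

From now on, we fix such an $a$ with $a\leq1/4$.

\section{Exponential mixing of the heat diffusion} \label{section_mixing}

The measure $T\wedge\omega_P$ has finite mass $\mathfrak m$, see \cite[Prop. 4.2]{DNS12}. Put $m:=\mathfrak m^{-1}T\wedge\omega_P$. Since $\omega_P$ is not assumed to be transversally H\"older, we treat functions and forms together. An {\it observable of class} $\Cc^\alpha$, $0<\alpha\leq1$, is a function on $X^*$ written as
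$$u=f+\theta/\omega_P,$$
where $f$ is a real function and $\theta$ a real $(1,1)$-form, both of class $\Cc^\alpha$ on $X$. The quotient is taken on the leaves. We put $\|u\|_{\Cc^\alpha}:=\|f\|_{\Cc^\alpha}+\|\theta\|_{\Cc^\alpha}$. Observables are bounded and continuous on $X^*$. We can now state our main result.

\begin{theorem} \label{th_mixing}
Let $\Fc$ be a holomorphic foliation on a compact K\"ahler surface, with only hyperbolic singularities and without non-zero directed positive closed currents. There is $\kappa>0$ such that, for $0<\alpha\leq1$ and for every observable $u$ of class $\Cc^\alpha$,
$$|S_tu(x)-\langle m,u\rangle|\leq C_\alpha\,\rho(x)^{1/4}e^{-\kappa\alpha t}\|u\|_{\Cc^\alpha}
\quad\mbox{for all }x\in X^*,\ t\geq0.$$
\end{theorem}

Put $N(v):=\sup_{X^*}\rho^{-a}|v|$. For a non-zero observable $u$ of class $\Cc^1$, write $u_t:=S_tu$ and
$$M_u(t):=\max\Big\{e^{-\gamma t}\|u\|_{\Cc^1},\ \sup_{0\leq s\leq t}e^{-\gamma(t-s)}N(u_s)\Big\}.$$
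The following proposition replaces the Doeblin--Fortet inequality.

\begin{proposition} \label{prop_equi}
The family of all the functions $u_t/M_u(t)$, with $u$ as above and $t\geq0$, is equicontinuous on each compact subset of $X^*$.
\end{proposition}
\proof
Near $E$, we have $\omega\lesssim\|x\|^2g$, and $\theta/\beta$ is a constant times $\rho^2\theta(Z,\overline Z)$. So $f$ and $\theta/\beta$ are bounded, and their differentials have $g$-norm $O(\rho^{-1}\|u\|_{\Cc^1})$. A unit vector for the Poincar\'e metric has $g$-norm $O(\rho)$. Since $u=f+e^{-\varphi}\theta/\beta$, we get $|u|+|\nabla u|\lesssim\|u\|_{\Cc^1}$.

For $0<s\leq1$, the usual estimates for Lipschitz initial data give $|\nabla u_s|+s^{1/2}|\nabla^2u_s|\lesssim\|u\|_{\Cc^1}$. For $s\geq1$, we use interior estimates on $[s-1,s]\times B(0,1)$. Fix $t$ and put $M:=M_u(t)$. We obtain $|\nabla u_t|\lesssim\rho^aM$ and
\begin{equation} \label{eq_interior}
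|u_s|+[u_s]_2\lesssim\rho^a(1+s^{-1/2})e^{\gamma(t-s)}M\quad\mbox{for}\quad0<s\leq t.
\end{equation}
In view of the gradient bound, it suffices to compare $u_t(x)$ and $u_t(y)$ for $x,y$ as in Proposition \ref{prop_barrier}.

Put $U_s:=u_s\circ\Psi-u_s\circ\phi_x$. By Lemma \ref{lemma_shadow},
$$|(\partial_s-\Delta)U_s|=|(\Delta u_s)\circ\Psi-\Delta(u_s\circ\Psi)|\lesssim(d+|\Phi|)\,[u_s]_2\circ\Psi .$$
We also have $|U_0|\lesssim(d+|\Phi|)\|u\|_{\Cc^1}$ and $\rho\circ\Psi\simeq\rho\circ\phi_x$. Multiplication by $\psi$ produces the extra terms $U_s\Delta\psi$ and $2\nabla\psi\cdot\nabla U_s$. Property (iii), Corollary \ref{cor_metric} and \eqref{eq_interior} therefore give
$$|(\partial_s-\Delta)(\psi U_s)|\lesssim(1+s^{-1/2})e^{\gamma(t-s)}M\,\Xi,\qquad
|\psi U_0|\lesssim e^{\gamma t}M\,\Xi .$$

Let $b(s):=(2-e^{-\sqrt s})e^{\gamma(t-s)}$. By (ii),
$$(\partial_s-\Delta)(b\,\Xi)\geq(b'+2\gamma b)\Xi\gtrsim(1+s^{-1/2})e^{\gamma(t-s)}\Xi .$$
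For a large constant $A$, the positive part of $\pm\psi U_s-AMb(s)\Xi$, extended by zero, is thus a bounded subsolution of the heat equation on $[0,t]\times\D$. It vanishes for $s=0$, hence identically. At $s=t$ and $\xi=0$, property (i) gives
$$|u_t(y)-u_t(x)|\leq4A\delta M.$$
Here $A$ is independent of $u,t,\delta$, and $\delta$ is arbitrary.
\endproof

We also need the convergence without a rate. This is the only place where the uniqueness in Theorem \ref{th_unique} is used. Let $p_{x,t}$ be the probability measure $v\mapsto S_tv(x)$ on $X^*$.

\begin{lemma} \label{lemma_qualitative}
The function $\rho^{1/2}$ is $m$-integrable, and $\langle m,u_t\rangle=\langle m,u\rangle$ for observables $u$ of class $\Cc^1$. If $x_n$ stays in a compact subset of $X^*$ and $t_n\to\infty$, then $p_{x_n,t_n}\to m$ weakly on $X^*$.
\end{lemma}
\proof
Fix $x$. By Lemma \ref{lemma_lyap}, the integrals of $\rho^{1/2}$ against the measures $R^{-1}\int_0^Rp_{x,t}dt$ are bounded. So these measures are tight on $X^*$. Let $m'$ be a limit value as $R\to\infty$. For $f$ smooth on $X$, the function $\Delta f$ is bounded and continuous on $X^*$, and $\int_0^RS_t\Delta f\,dt=S_Rf-f$ is bounded. Thus $\langle m',\Delta f\rangle=0$. It follows that $\theta\mapsto\langle m',\theta/\omega_P\rangle$ is a directed positive $\ddbar$-closed current on $X$. By Theorem \ref{th_unique}, we have $m'=m$. Hence $\rho^{1/2}$ is $m$-integrable and
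\begin{equation} \label{eq_cesaro}
\frac1R\int_0^RS_tv(x)dt\to\langle m,v\rangle
\end{equation}
for every bounded continuous function $v$ on $X^*$. By Proposition \ref{prop_equi}, this applies to $u$ and to $u_t$. The two limits are equal, which gives the invariance.

Next, let $f$ be smooth on $X$. We show that $\partial_tS_tf\to0$ uniformly. The supremum of $\partial_tS_tf$ on $X^*$ is finite and non-increasing in $t$. Suppose that its limit $l$ is positive. Choose points $y_n$ where it is attained up to $1/n$ at time $n$. A subsequence of $(S_{n+s}f)\circ\phi_{y_n}$ converges to a bounded solution $h$ of the heat equation on $\R\times\D$. We have $\partial_sh\leq l$, with equality at $(0,0)$. By the strong maximum principle, $\partial_sh=l$ for $s\leq0$. This contradicts the boundedness of $h$. The same argument applies to $-f$.

By Proposition \ref{prop_equi}, the bounded family $(S_tf)$ is locally equicontinuous. Any limit value $v$, as $t\to\infty$, is bounded, continuous and, by the last paragraph, harmonic on the leaves. So $S_tv=v$, and \eqref{eq_cesaro} gives $v=\langle m,v\rangle=\langle m,f\rangle$. Therefore $S_tf\to\langle m,f\rangle$ locally uniformly. The last assertion follows, since the measures $p_{x_n,t_n}$ are tight by Lemma \ref{lemma_lyap}.
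\endproof

\noindent{\it Proof of Theorem \ref{th_mixing}.}
We can assume that $\langle m,u\rangle=0$. Consider first $\alpha=1$. Let $\Kc$ be the family of the functions $u_t/M_u(t)$, for all such $u\neq0$ and all $t\geq0$. It is locally equicontinuous, and its elements satisfy $|v|\leq\rho^a$ and $\langle m,v\rangle=0$.

\medskip\noindent
{\bf Claim.} The quantity $\sup_{v\in\Kc}N(S_sv)$ is bounded for $s\geq0$ and tends to $0$ as $s\to\infty$.

\medskip
Lemma \ref{lemma_lyap} gives $\rho^{-a}|S_sv|\leq e^{-cs}+C\rho^{-a}$. This proves the boundedness and reduces the convergence to compact subsets of $X^*$. Take $x_n$ in such a set, $v_n\in\Kc$ and $t_n\to\infty$. After extraction, $v_n$ converges locally uniformly to a function $v$. Since $a<1/2$, Lemmas \ref{lemma_lyap} and \ref{lemma_qualitative} show that $\rho^a$ is uniformly integrable for the measures $p_{x_n,t_n}$ and $m$. Hence $S_{t_n}v_n(x_n)\to\langle m,v\rangle=0$, and the claim is proved.

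\medskip
So there are constants $A\geq1$ and $t_0$, independent of $u$ and $t$, such that
$$N(u_{t+s})\leq AM_u(t)\ \mbox{ for }s\geq0,\qquad N(u_{t+s})\leq\tfrac12M_u(t)\ \mbox{ for }s\geq t_0.$$
Choose $t_1$ with $Ae^{-\gamma(t_1-t_0)}\leq1/2$. The definition of $M_u$ gives $M_u(t+t_1)\leq\frac12M_u(t)$. As $M_u\lesssim\|u\|_{\Cc^1}$, we obtain, with $\kappa:=t_1^{-1}\log2$,
$$|S_tu(x)-\langle m,u\rangle|\lesssim\rho(x)^ae^{-\kappa t}\|u\|_{\Cc^1}.$$

Now let $\alpha<1$ and put $\varepsilon:=\min\{1,\rho(x)^ae^{-\kappa t}\}$. Regularize $f$ and $\theta$ at scale $\varepsilon$. The uniform error is $O(\varepsilon^\alpha\|u\|_{\Cc^\alpha})$, and the regularized observable has $\Cc^1$ norm $O(\varepsilon^{\alpha-1}\|u\|_{\Cc^\alpha})$. Since $S_t$ contracts the uniform norm, we get $|S_tu(x)-\langle m,u\rangle|\lesssim\varepsilon^\alpha\|u\|_{\Cc^\alpha}$. This implies the theorem because $a\leq1/4$.
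\hfill$\square$

\begin{remark}\rm
Since $\rho^{1/4}\in L^2(m)$, correlations decay exponentially: for $v\in L^2(m)$,
$$|\langle m,vS_tu\rangle-\langle m,u\rangle\langle m,v\rangle|\lesssim e^{-\kappa\alpha t}\|u\|_{\Cc^\alpha}\|v\|_{L^2(m)}.$$
The constant $\kappa$ comes from a compactness argument, and the proof gives no explicit value for it.
\end{remark}

\section{Speed of equidistribution of the leaves} \label{section_speed}

We turn to the geometric averages. Besides the currents $\tau_r^x$ of the introduction, consider the Birkhoff type probability measures of \cite{DNS12},
$$m_{x,r}:=\frac1{\Lambda(r)}(\phi_x)_*\Big(\log^+\frac r{|\xi|}\,\omega_P\Big),\qquad
\Lambda(r):=\int_\D\log^+\frac r{|\xi|}\,\omega_P=2\pi\log\frac1{1-r^2}\cdot$$

\begin{theorem} \label{th_speed}
Let $\Fc$ be as in Theorem \ref{th_mixing} and let $0<\alpha\leq1$. There is $C>0$ such that for all $x\in X^*$ and $0<r<1$, and for all $(1,1)$-forms $\theta$ and functions $f$ of class $\Cc^\alpha$ on $X$,
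$$|\langle\tau_r^x-T,\theta\rangle|\leq\frac{C\|\theta\|_{\Cc^\alpha}}{\Tc_x(r)},\qquad
|\langle m_{x,r}-m,f\rangle|\leq\frac{C\rho(x)^{1/4}\|f\|_{\Cc^\alpha}}{\Lambda(r)},$$
and
$$\big|\Tc_x(r)-\mathfrak m^{-1}\Lambda(r)\big|\leq C\rho(x)^{1/4}.$$
\end{theorem}

As in Chen's example \cite{Chen}, we combine Jensen's formula with a solution of the leafwise Poisson equation.

\begin{proposition} \label{prop_poisson}
Let $u=f+\theta/\omega_P$ be an observable of class $\Cc^\alpha$ with $\langle m,u\rangle=0$. There is a continuous function $v$ on $X^*$, of class $\Cc^2$ on the leaves, such that
$$\Delta v=u\quad\mbox{and}\quad|v|\lesssim\rho^{1/4}\|u\|_{\Cc^\alpha}.$$
If $f=0$, then $|v|\lesssim\|\theta\|_{\Cc^\alpha}$.
\end{proposition}
\proof
Assume $\|u\|_{\Cc^\alpha}=1$ and put $v:=-\int_0^\infty S_tu\,dt$. The functions $S_tu$ are continuous, by Proposition \ref{prop_equi} and uniform approximation. By Theorem \ref{th_mixing}, the integral converges locally uniformly and $|v|\lesssim\rho^{1/4}$. On each leaf, $\Delta\int_0^RS_tu\,dt=S_Ru-u$ in the sense of distributions. So $\Delta v=u$. Since $u$ is H\"older on the leaves, $v$ is $\Cc^2$ on them.

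Suppose that $f=0$. Near $E$, we have $|u|\leq A\Delta\|x\|^2$ for some constant $A$. For $\delta>0$, the function
$$\pm v+A\|x\|^2-\delta\rho^{1/2}$$
is continuous and strictly subharmonic on the leaves in a fixed punctured ball around a singular point. It tends to $-\infty$ at the center, so its maximum is attained on the boundary sphere. Letting $\delta\to0$, we see that $|v|\lesssim1$.
\endproof

\noindent{\it Proof of Theorem \ref{th_speed}.}
We can take $f$ and $\theta$ real. For $u,v$ as in Proposition \ref{prop_poisson}, Jensen's formula reads
\begin{equation} \label{eq_jensen}
\int_\D\log^+\frac r{|\xi|}\,\phi_x^*(u\,\omega_P)=\int_0^{2\pi}v(\phi_x(re^{is}))ds-2\pi v(x).
\end{equation}
Take first $u=(\theta-\langle T,\theta\rangle\omega)/\omega_P$. The left-hand side is $\Tc_x(r)\langle\tau_r^x-T,\theta\rangle$, and the right-hand side is $O(\|\theta\|_{\Cc^\alpha})$ because $v$ is bounded. This is the first estimate.

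In general, Lemma \ref{lemma_lyap} shows that the right-hand side of \eqref{eq_jensen} is $O(\rho(x)^{1/4}\|u\|_{\Cc^\alpha})$. The choices $u=f-\langle m,f\rangle$ and $u=\omega/\omega_P-\mathfrak m^{-1}$ give the two other estimates.
\hfill$\square$

\begin{remark}\rm
The speed for $\tau_r^x$ is optimal at every point $x$. Choose a smooth function $f$ with $f(x)\neq\langle m,f\rangle$ and put $\theta:=i\ddbar f$, so that $\langle T,\theta\rangle=0$. Suppose that $\langle\tau_r^x,\theta\rangle=o(1/\Tc_x(r))$. By Jensen's formula, the mean of $f\circ\phi_x$ on $\{|\xi|=r\}$ then tends to $f(x)$ as $r\to1$. The heat kernel is radial and its mass leaves every compact subset of $\D$. So $S_tf(x)\to f(x)$, which contradicts Theorem \ref{th_mixing}.
\end{remark}

The classical martingale method now describes the fluctuations along random paths.

\begin{corollary}
Let $x\in X^*$ and let $(W_t)$ be the Brownian motion on $L_x$ with generator $\Delta$, started at $x$. For $u,v$ as in Proposition \ref{prop_poisson}, the random variable $t^{-1/2}\int_0^tu(W_s)ds$ converges in law to the centered Gaussian, possibly degenerate, of variance $2\langle m,|\nabla v|^2\rangle$.
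\end{corollary}
\proof
By It\^o's formula, $\int_0^tu(W_s)ds=v(W_t)-v(x)-Q_t$, where $Q$ is a continuous martingale with quadratic variation $\langle Q\rangle_t=2\int_0^t|\nabla v|^2(W_s)ds$. Interior estimates give $|\nabla v|\lesssim\rho^{1/4}$ and locally uniform H\"older bounds for $\nabla v$ on the plaques. Since $v$ and $\varphi$ are continuous, so is $|\nabla v|^2$.

By Lemma \ref{lemma_lyap}, the expectations of $v(W_t)^2$ and of $Q_t^2$ are $O(1)$ and $O(t)$. Applying this to $f-\langle m,f\rangle$, we see that the time averages of any smooth function $f$ on $X$ converge in $L^1$ to $\langle m,f\rangle$. For any $\delta>0$, the function $|\nabla v|^2$ differs from such an $f$ by at most $\delta\rho^{3/4}$. Using Lemma \ref{lemma_lyap} again, we get $t^{-1}\langle Q\rangle_t\to2\langle m,|\nabla v|^2\rangle$ in $L^1$. A continuous martingale with this property satisfies the central limit theorem, with the limit as variance \cite[Th. 7.1.4]{EK}.
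\endproof

\begin{remark}\rm
The absence of directed closed currents is used in Lemma \ref{lemma_gap}, and the fact that the codimension is one is used throughout Sections \ref{section_metric} and \ref{section_leaves}. We obtain no rate for foliations with an invariant compact curve, nor for foliations by curves in higher dimension.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Agmon} S. Agmon, {\it Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.

\bibitem{Brunella} M. Brunella, Inexistence of invariant measures for generic rational differential equations in the complex domain, {\it Bol. Soc. Mat. Mexicana} {\bf 12} (2006), 43--49.

\bibitem{Chavel} I. Chavel, {\it Eigenvalues in Riemannian geometry}, Academic Press, 1984.

\bibitem{Chen} Z. Chen, Answers to three problems in Dinh--Sibony's list on holomorphic foliation theory, arXiv:2610.00228 (2026).

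\bibitem{DK} B. Deroin, V. Kleptsyn, Random conformal dynamical systems, {\it Geom. Funct. Anal.} {\bf 17} (2007), 1043--1105.

\bibitem{DKW} T.-C. Dinh, L. Kaufmann, H. Wu, Products of random matrices: a dynamical point of view, {\it Pure Appl. Math. Q.} {\bf 17} (2021), 933--969.

\bibitem{DNS12} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Heat equation and ergodic theorems for Riemann surface laminations, {\it Math. Ann.} {\bf 354} (2012), 331--376.

\bibitem{DNS14} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Entropy for hyperbolic Riemann surface laminations II, in {\it Frontiers in complex dynamics}, Princeton Univ. Press, 2014.

\bibitem{DNS22} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Unique ergodicity for foliations on compact K\"ahler surfaces, {\it Duke Math. J.} {\bf 171} (2022), 2627--2698.

\bibitem{DS} T.-C. Dinh, N. Sibony, Some open problems on holomorphic foliation theory, {\it Acta Math. Vietnam.} {\bf 45} (2020), 103--112.

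\bibitem{EK} S. Ethier, T. Kurtz, {\it Markov processes: characterization and convergence}, Wiley, 1986.

\bibitem{FS} J.E. Forn\ae ss, N. Sibony, Unique ergodicity of harmonic currents on singular foliations of $\P^2$, {\it Geom. Funct. Anal.} {\bf 19} (2010), 1334--1377.

\bibitem{Furstenberg} H. Furstenberg, Noncommuting random products, {\it Trans. Amer. Math. Soc.} {\bf 108} (1963), 377--428.

\bibitem{Garnett} L. Garnett, Foliations, the ergodic theorem and Brownian motion, {\it J. Funct. Anal.} {\bf 51} (1983), 285--311.

\bibitem{HM} M. Hairer, J. Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations, {\it Ann. Probab.} {\bf 36} (2008), 2050--2091.

\bibitem{Jouanolou} J.-P. Jouanolou, {\it \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. {\bf 708}, Springer, 1979.

\bibitem{LePage} \'E. Le Page, Th\'eor\`emes limites pour les produits de matrices al\'eatoires, in Lecture Notes in Math. {\bf 928}, Springer, 1982, 258--303.

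\bibitem{LNS} A. Lins Neto, M. Soares, Algebraic solutions of one-dimensional foliations, {\it J. Differential Geom.} {\bf 43} (1996), 652--673.

\bibitem{Nguyen} V.-A. Nguy\^en, Singular holomorphic foliations by curves I: integrability of holonomy cocycle in dimension 2, {\it Invent. Math.} {\bf 212} (2018), 531--618.

\bibitem{Sullivan} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, {\it Invent. Math.} {\bf 36} (1976), 225--255.

\end{thebibliography}

\end{document}
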